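\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\nt}[1]{\|#1\|_{\mathbb R/\mathbb Z}}

\begin{document}
\title[The Weil representation on very small subgroups]{The Weil Representation on Very Small Subgroups and Quantum Unique Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all eigenfunctions of a quantized cat map become equidistributed along primes $p$ as soon as the period of the map modulo $p$ is more than quasi-polynomial in $\log p$. The results of Kurlberg--Rudnick and Bourgain require a power of $p$. With a suitable notion of period, the theorem holds in all dimensions, and for composite moduli with one prime factor of large period. The proof uses no bound on exponential sums. It rests on an uncertainty principle which can be applied at one scale after another with no loss in its constants.
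\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Weil representation and the cat map}
A matrix $A\in Sp(2g,\Z)$ acts on the torus $\mathbb R^{2g}/\Z^{2g}$. For every $N$ it has a quantization $U_N(A)$, a unitary operator on a space of dimension $N^g$ \cite{HB}. When $N$ is an odd prime, this is the operator attached to $A$ by the Weil representation. The central question is whether \emph{all} eigenfunctions of $U_N(A)$ become equidistributed as $N\to\infty$. This property is called quantum unique ergodicity. Quantum chaos is the application which Gurevich and Hadani give as motivation for their geometric Weil representation \cite{GH1}.

Their sheaf controls sums over a whole torus of the finite symplectic group. It gives the optimal bound for the Hecke eigenfunctions of Kurlberg and Rudnick \cite{KR1,GH2}. An arbitrary eigenfunction has only the symmetry of the cyclic group generated by $A$, and the answer depends on the order of this group, the \emph{period}.

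For $g=1$, Faure, Nonnenmacher and De Bi\`evre \cite{FND} showed that equidistribution fails along certain moduli whose period is of order $\log N$. Kurlberg and Rudnick \cite{KR2} proved it for periods somewhat larger than $N^{1/2}$, under a genericity condition. Bourgain \cite{Bo} proved it for primes $p$ with period at least $p^{\varepsilon}$; see also \cite{OSV}. For $g>1$, Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS} proved it for almost all $N$, using split primes of polynomially large period. Prime powers are treated in \cite{BS}. Thus the known counterexamples and the known positive results are exponentially far apart. In this paper we reduce the gap, for primes, to a quasi-polynomial one.

\subsection{Invariant presentation and change of scale}
The works above count additive relations among the powers of $A$. We use instead the failure of the Heisenberg operators to commute. Suppose that the operators attached to an orbit $A^tn$ have large expectations in one state. Their commutators are given by the phases $\theta(t)=\omega(A^tn,n)/N$. We show that, on a suitable arithmetic progression, $\theta$ is so close to a short trigonometric polynomial that its Hankel determinants vanish. This forces a cyclotomic relation modulo $N$, and hence a short period.

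The usual uncertainty inequality (compare \cite{GHG,XSW}) shows that $\theta$ is approximately a trigonometric polynomial, but with far too little precision. The new step, Theorem \ref{REN}, says that the \emph{error} of such an approximation satisfies an uncertainty inequality again, with a constant independent of the scale. We prove it by passing to the invariant presentation of the state \cite{GH1} and estimating the entropy of a random walk on phase space.

Several tools are borrowed. The probability measure attached to a state is the characteristic distribution used in \cite{GNW}. The sampling argument is Maurey's, as used in \cite{CLS}, and regular Bohr sets are due to Bourgain. The variance bound for reversible chains is Ball's \cite{Ba}, and the passage from slow entropy growth to approximate invariance follows \cite{KV}. The use of Hankel determinants goes back to Kronecker and Pisot \cite{Sa}. The application of Dobrowolski's theorem to geometric progressions modulo $p$ is due to Konyagin \cite{Ko}.

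\subsection{Results}
\begin{enumerate}
\item The main result is Theorem \ref{MAIN}. It holds for every modulus, every symplectic matrix and every state, and shows that a large average matrix coefficient forces a cyclotomic relation.
\item We deduce quantum unique ergodicity in all dimensions (Theorem \ref{QUE}). For $g=1$ and prime $p$, the error is at most $\varepsilon$ once the period exceeds
\[\exp\big((\log\log p)^{C}\big),\]
where $C$ depends on $\varepsilon$ and on the observable.
\item For a given error, at most $\exp((\log\log X)^{C})$ primes up to $X$ are exceptional. We also bound the number of exceptional integers (Corollary \ref{COUNT}).
\item Matrix coefficients in the Weil representation decay for eigenvectors of very small subgroups of a torus (Corollary \ref{WEIL}).
\end{enumerate}
We do not obtain a power saving, and we do not reach periods comparable to $\log N$.

\subsection{Structure of the paper}
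\begin{itemize}
\item Section \ref{PRE} recalls the Heisenberg representation and the quantized cat map.
\item Section \ref{INV} attaches classical data to a state and formulates the uncertainty principle.
\item Section \ref{RES} states the main theorem and its applications.
\item Appendix \ref{PM} proves the main theorem.
\item Appendix \ref{PR} proves the uncertainty principle.
\item Appendix \ref{PA} proves the applications.
\end{itemize}

\section{Preliminaries}\label{PRE}

We write $e(x)=e^{2\pi ix}$, and $\nt{x}$ for the distance from $x$ to $\Z$. The symbol $\E$ denotes an expectation or a uniform average. Inner products are linear in the first variable.

\subsection{The Heisenberg representation}
Let $V=(\Z/N\Z)^{2g}$, with the standard symplectic form $\omega$. We regard the Heisenberg representation as a family of unitary operators $\pi(v)$, $v\in V$, on a Hilbert space $\mathcal H$ of dimension $N^g$. Here $\pi(0)=Id$, the product $\pi(v)\pi(w)$ is a scalar multiple of $\pi(v+w)$, and
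\begin{equation}\label{CCR}
\pi(v)\pi(w)=e(\omega(v,w)/N)\,\pi(w)\pi(v).
\end{equation}
It follows that $\Tr\pi(v)=0$ for $v\neq0$, so the operators $N^{-g/2}\pi(v)$ form an orthonormal basis of $End(\mathcal H)$. Expansion in this basis is the Weyl transform, or invariant presentation, of \cite{GH1}. Parseval's identity reads
\begin{equation}\label{PAR}
\Tr(MM'^*)=N^{-g}\sum_{y\in V}\Tr(\pi(y)M)\,\overline{\Tr(\pi(y)M')}.
\end{equation}

\subsection{The quantized cat map}
For $n\in\Z^{2g}$, the quantization $T_N(n)$ of the function $e(n\cdot x)$ equals $\pi(n\bmod N)$ up to a scalar of modulus one, and $T_N(0)=Id$. For a smooth function $F$ on the torus, put $Op_N(F)=\sum_n\widehat F(n)T_N(n)$. By $U_N(A)$ we mean any unitary operator which conjugates each $T_N(n)$ to a scalar multiple of $T_N(An)$. This covers the usual quantizations, up to transposing or inverting $A$. Define
\[
\Delta_A(F,N)=\max_{\varphi,\varphi'}\Big|\langle Op_N(F)\varphi,\varphi'\rangle-\langle\varphi,\varphi'\rangle\int F\Big|,
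\]
where $\varphi,\varphi'$ run over the unit eigenvectors of $U_N(A)$.

\subsection{Functions on a cyclic group}
For a function $u=\sum_\chi\widehat u(\chi)\chi$ on a finite cyclic group $\T$, put $\|u\|_{\mathcal A}=\sum|\widehat u(\chi)|$. If $\xi,\xi'$ are functions on $\T$ with values in a Hilbert space, Parseval's identity gives
\begin{equation}\label{COR}
\big\|z\mapsto\E_t\langle\xi(t+z),\xi'(t)\rangle\big\|_{\mathcal A}\le(\E\|\xi\|^2)^{1/2}(\E\|\xi'\|^2)^{1/2}.
\end{equation}
A \emph{trigonometric polynomial} is a function presented as $\RE\sum_{i=1}^da_i\chi_i$, with characters $\chi_i$ and $a_i\ne0$. Its \emph{length} is $d$ and its \emph{mass} is $\sum|a_i|$. A \emph{Gram kernel} is a function $(s,t)\mapsto\langle\xi_s,\xi'_t\rangle$, with $\xi_s,\xi'_t$ in the unit ball of a Hilbert space.

\section{Invariant presentation of a state}\label{INV}

\subsection{The classical data}
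Fix $A\in Sp(V,\omega)$, a vector $n\in V$ and a unit vector $\varphi\in\mathcal H$. Let $P$ be the order of $A$, and let $\T=\Z/P\Z$. For $t\in\T$ and $y\in V$ put
\[
v_t=A^tn,\qquad\theta(t)=\omega(v_t,v_0)/N,\qquad X_t(y)=\omega(y,v_t)/N.
\]
The last two take values in $\mathbb R/\Z$, and
\begin{equation}\label{SHIFT}
X_t(y+v_s)=X_t(y)+\theta(s-t).
\end{equation}
Put $a(y)=\langle\pi(y)\varphi,\varphi\rangle$ and $\xi_t=\overline{a(v_t)}\,\pi(v_t)\varphi$, and define
\[
f(z)=\E_\tau\langle\xi_\tau,\xi_{\tau+z}\rangle,\qquad
\psi(y)=\big(N^{-g}\,\E_\tau|a(A^\tau y)|^2\big)^{1/2}.
\]
The function $\psi$ is $A$-invariant, and $\sum_y\psi(y)^2=1$ by \eqref{PAR}.

\begin{lemma}\label{DATA}
The following hold.
\begin{enumerate}
\item $\E_zf(z)\ge(\E_t|a(v_t)|^2)^2$.
\item $\|f\|_{\mathcal A}\le1$ and $\|f\,e(\theta)\|_{\mathcal A}\le1$.
\item For $s\in\T$ and non-empty $S\subset\T$,
\[
|\E_{t\in S}f(s-t)|\le\sum_y\psi(y)\psi(y+v_s)\,|\E_{t\in S}\,e(X_t(y))|.
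\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\E f=\|\E\xi_t\|^2\ge|\langle\E\xi_t,\varphi\rangle|^2$, which is (1). By \eqref{CCR},
\[
f(z)e(\theta(z))=\E_\tau\langle\xi'_{\tau+z},\xi'_\tau\rangle,\qquad\xi'_t=a(v_t)\pi(v_t)^*\varphi.
\]
Hence (2) follows from \eqref{COR}.

Let $\Pi$ be the orthogonal projection on $\varphi$. Apply \eqref{PAR} to $M=\pi(v_s)^*\pi(v_t)\Pi\pi(v_t)^*$ and $M'=\Pi$. This gives
\[
\overline{a(v_t)}\,\langle\pi(v_t)\varphi,\pi(v_s)\varphi\rangle=N^{-g}\sum_yc(y,s)\,a(y)\overline{a(y+v_s)}\,e(X_t(y)),
\]
where $|c(y,s)|=1$ and $c(y,s)$ does not depend on $t$. Replace $(s,t,y)$ by $(s+\tau,t+\tau,A^\tau y)$ and average over $t\in S$. We get
\[
|\E_{t\in S}\langle\xi_{t+\tau},\xi_{s+\tau}\rangle|\le N^{-g}\sum_y|a(A^\tau y)|\,|a(A^\tau(y+v_s))|\,|\E_{t\in S}\,e(X_t(y))|.
\]
Averaging over $\tau$ and applying Cauchy--Schwarz proves (3).
\end{proof}

\subsection{The uncertainty principle}
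Parts (1) and (2) of the lemma express $e(\theta)$, on a dense set, as a quotient of two functions of bounded Fourier norm. The next theorem gives a similar expression for $e(\theta-\theta_0)$, where $\theta_0$ approximates $\theta$. See Appendix \ref{PR} for the proof.

\begin{theorem}[Change of scale]\label{REN}
For every $\alpha\in(0,1)$ there are $\delta_0,\alpha'>0$, depending only on $\alpha$, with the following property. Let $s,t$ be independent and uniform in non-empty sets $R,S\subset\T$. Let $k\ge1$ be an integer and $\theta_0=\RE\sum a_i\chi_i$. Assume that
\begin{enumerate}
\item[(a)] $|\E f(s-t)|\ge\alpha$;
\item[(b)] $\E\nt{(\theta-\theta_0)(s-t)}^2\le\delta_0/k$;
\item[(c)] there are $w_i>0$ with $\sum w_i\le\delta_0$ and $\sum\log(1+k|a_i|^2/w_i)\le k$.
\end{enumerate}
Then there are a sign $\sigma$ and a function $U$ on $R\times S$ with $\E U(s,t)\ge\alpha'$, such that both
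\[
U(s,t)\qquad\text{and}\qquad U(s,t)\,e\big(\sigma(\theta-\theta_0)(s-t)\big)
\]
are Gram kernels.
\end{theorem}

The point is that $\alpha'$ depends neither on $k$ nor on the mass of $\theta_0$.

\section{Quantum unique ergodicity}\label{RES}

\subsection{The main theorem}
The following is proved in Appendix \ref{PM}.

\begin{theorem}[Cyclotomic relation]\label{MAIN}
For every $g\ge1$ and $\varepsilon\in(0,1)$ there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, $A\in Sp(V,\omega)$ and $n\in V$. Suppose that some unit vector $\varphi\in\mathcal H$ satisfies
\begin{equation}\label{BIAS}
\E_{t\in\T}|\langle\pi(A^tn)\varphi,\varphi\rangle|^2\ge\varepsilon.
\end{equation}
Then there are integers $z$ and $q$, with $1\le q\le\exp((\log\log N)^C)$, and a possibly empty product $\Psi$ of cyclotomic polynomials, of degree at most $(\log N)^3$, such that
\[
\omega\big(\Psi(A^q)A^{z+jq}n,\,n\big)=0\quad\text{in }\Z/N\Z\text{ for all }j\in\Z.
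\]
\end{theorem}

\subsection{Applications}
The proofs of the statements below are in Appendix \ref{PA}.

Let $\lambda_1,\dots,\lambda_{2g}\in\overline\F_p$ be the eigenvalues of $A$ modulo a prime $p$, with multiplicity. Let $o(A,p)$ be the least multiplicative order of a ratio $\lambda_i/\lambda_j$ with $i\ne j$. If $g=1$ and $p\nmid(\Tr A)^2-4$, then $o(A,p)$ is the period of $A$ modulo $p$, or half of it.

\begin{theorem}[Decay in every state]\label{DECAY}
For every $g$ and $\varepsilon\in(0,1)$ there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, $A\in Sp(V,\omega)$ and $n\in V$. Suppose that some prime $p\mid N$ satisfies $o(A,p)>\exp((\log\log N)^C)$, and that $\omega(A^tn,n)\not\equiv0\pmod p$ for some $t$. Then all unit vectors $\varphi,\varphi'\in\mathcal H$ satisfy
\[
\E_t|\langle\pi(A^tn)\varphi,\varphi'\rangle|^2\le4\varepsilon.
\]
\end{theorem}

\begin{theorem}[Quantum unique ergodicity]\label{QUE}
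Let $A\in Sp(2g,\Z)$ have no non-zero invariant isotropic subspace over $\mathbb Q$. For every smooth $F$ and every $\varepsilon>0$ there is $C$ such that $\Delta_A(F,N)\le\varepsilon$ for all large $N$ which have a prime factor $p$ with
\[
o(A,p)>\exp\big((\log\log N)^C\big).
\]
In particular, quantum unique ergodicity holds along every sequence of primes with $\log\log o(A,p)/\log\log\log p\to\infty$.
\end{theorem}

The condition on $A$ is necessary, by Kelmer \cite{Ke}. It is automatic for a hyperbolic matrix in $SL_2(\Z)$.

\begin{corollary}[Exceptional moduli]\label{COUNT}
Assume in addition that $A$ has distinct complex eigenvalues, no ratio of two of which is a root of unity. For every smooth $F$ and every $\varepsilon>0$ there is $C$ such that, for large $X$,
\begin{align*}
\#\{p\le X\text{ prime}:\Delta_A(F,p)>\varepsilon\}&\le\exp\big((\log\log X)^C\big),\\
\#\{N\le X:\Delta_A(F,N)>\varepsilon\}&\le X\exp\big(-\log X/(\log\log X)^C\big).
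\end{align*}
\end{corollary}

These are the hypotheses of the main theorem of \cite{KORS}, which gives $o(X)$ for the second count.

\begin{corollary}[Small subgroups]\label{WEIL}
For every $\varepsilon>0$ there is $C$ such that the following holds for all large primes $p$. Let $H$ be a subgroup of a torus in $SL_2(\F_p)$ with $|H|\ge\exp((\log\log p)^C)$, and let $v\in\F_p^2$ lie on no $H$-invariant line. Then $|\langle\pi(v)\varphi,\varphi'\rangle|\le\varepsilon$ for all unit eigenvectors $\varphi,\varphi'$ of $H$ in the Weil representation.
\end{corollary}

\begin{remark}
If $v$ lies on an invariant line, the operators $\pi(hv)$ commute, and the problem becomes that of bounding exponential sums over a subgroup of $\F_p^\times$, as in \cite{BGK}. Our method says nothing about those sums.
\end{remark}

\appendix

\section{Proof of the main theorem}\label{PM}

We use the notation of Section \ref{INV} and assume \eqref{BIAS}. Thus $\E f\ge\varepsilon^2$. Put $\alpha=\varepsilon^2/8$, take $\delta_0$ and $\alpha'$ from Theorem \ref{REN}, and let $\delta=\min(\delta_0/2,10^{-3})$. A large integer $m=m(\varepsilon)$ will be fixed in Step 4 of Section \ref{IND}. Put
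\[
L=\log N,\quad\ell=\log L,\quad\kappa=L^{-10},\quad\Lambda=2\lceil\ell^6\rceil,\quad\eta=\Lambda^{-m-1}.
\]
Implied constants may depend on $\varepsilon$, but not on $m$. Throughout, $N$ is large in terms of $g$, $\varepsilon$ and $m$.

\subsection{Bohr sets}
For a non-empty set $\Gamma$ of characters of $\T$, let $B(\Gamma,\rho)$ be the set of $t$ with $\nt{\arg\chi(t)/2\pi}<\rho$ for all $\chi\in\Gamma$. Every interval $[\rho_0,2\rho_0]$ with $0<\rho_0<1$ contains a \emph{regular} radius $\rho$ \cite[Lemma 4.25]{TV}. We need only the property
\[
|B(\Gamma,(1+\tau)\rho)|\le(1+100|\Gamma|\tau)|B(\Gamma,\rho)|\qquad\text{for }0\le\tau\le1/(100|\Gamma|).
\]
All our Bohr sets will be regular, with $|\Gamma|\le L$ and $\rho\le1$. The group $\T$ itself is one, with $\Gamma=\{1\}$ and $\rho=1$. For $B=B(\Gamma,\rho)$ and $B'=B(\Gamma',\rho')$, write $B'\prec B$ if $\Gamma'\supset\Gamma$ and $L^{-12}\le\rho'/\rho\le2L^{-12}$. Such a $B'$ exists for each $\Gamma'$, and
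\begin{equation}\label{REG}
|B+B'|\le(1+\kappa)|B|,\qquad|(B+b)\triangle B|\le2\kappa|B|\quad(b\in B').
\end{equation}

\begin{lemma}[Sampling]\label{SAM}
Let $\|u\|_{\mathcal A}\le4$ and $\emptyset\ne S\subset\T$. There are a set $\Gamma_u$ of $O(\eta^{-6}\ell)$ characters and a function $u^\flat$ such that $|u-u^\flat|\le\eta^3$ on all but a proportion $\kappa$ of $S$. Moreover $|u^\flat(x+b)-u^\flat(x)|\le\eta^3$ for all $x\in\T$ and $b\in B(\Gamma_u,2L^{-12})$.
\end{lemma}

\begin{proof}
Sample characters independently, with probabilities proportional to $|\widehat u(\chi)|$. Let $u^\flat$ be the average of the corresponding functions $\|u\|_{\mathcal A}\,\chi\,\widehat u(\chi)/|\widehat u(\chi)|$. By Hoeffding's inequality, $O(\eta^{-6}\ell)$ samples make the probability of an error larger than $\eta^3$ at most $\kappa$ at each point. Some sample therefore satisfies the first assertion. The second holds because $\|u^\flat\|_{\mathcal A}\le4$.
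\end{proof}

\begin{lemma}[Selection]\label{SEL}
Let $B'\prec B$. Let $|u|\le1$ and $\E_{x+B}\RE u\ge\beta\ge8\kappa$, and let $g_1,\dots,g_5$ be non-negative functions on $\T$. Then some $x'$ satisfies
\[
\E_{x'+B'}\RE u\ge\beta/2,\qquad
\E_{x'+B'}g_i\le\frac{24}\beta\big(\E_{x+B}g_i+2\kappa\max g_i\big)\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Choose $x'$ uniformly in $x+B$ and use \eqref{REG}. The first inequality has probability at least $\beta/4$. Each of the others fails with probability at most $\beta/24$.
\end{proof}

\subsection{Construction of the approximation}\label{IND}

\begin{definition}
Let $k$ be a power of $\Lambda$ with $\eta^{-5}\le k\le L^3$. A \emph{decomposition at scale $k$} consists of a translate $x+B$ of a Bohr set and two trigonometric polynomials $\theta_1,\theta_2$. With $h=\nt{\theta-\theta_1-\theta_2}$, we require:
\begin{enumerate}
\item[(D1)] $\theta_1$ has length at most $k/\Lambda$ and mass at most $k$, and $\theta_2$ has length at most $k$ and mass at most $\delta$;
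\item[(D2)] $\E_{x+B}h^2\le\delta/k$;
\item[(D3)] $h\le\eta$ and $\RE f\ge2\alpha$ on all but a proportion $k\kappa$ of $x+B$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{DEC}
There is a decomposition at some scale $k\in[L^2,L^3]$ whose Bohr set $B(\Gamma,\rho)$ satisfies $|\Gamma|\ll\eta^{-6}\ell^2$ and $\rho\ge\exp(-40\ell^2)$.
\end{proposition}

\begin{proof}
We begin at scale $\eta^{-5}$. Apply Lemma \ref{SAM} to $f$ and $fe(\theta)$ on $S=\T$, and take $B\prec\T$ with the resulting characters. By Lemma \ref{SEL} there is $x$ with $\E_{x+B}\RE f\ge\varepsilon^2/2$, such that $f$ and $fe(\theta)$ are each within $2\eta^3$ of a constant outside a proportion $O(\kappa)$ of $x+B$. Outside this exceptional set, $\RE f\ge2\alpha$, and $\theta$ is within $O(\eta^3)$ of a constant modulo $1$. Take this constant for $\theta_1$, and take $\theta_2=0$.

Now suppose that we have a decomposition at a scale $k<L^2$. We construct one at a scale $k'\in[\Lambda^2k,\Lambda^{m+1}k]$. Let $\theta_3$ be the representative of $\theta-\theta_1-\theta_2$ in $(-\frac12,\frac12]$, so that $h=|\theta_3|$.

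\emph{Step 1. Uncertainty for the error.}
Take $B_1\prec B$ and $B_2\prec B_1$ without adding characters. We apply Theorem \ref{REN} with $R=x+B$, $S=B_1$ and $\theta_0=\theta_1+\theta_2$. Conditions (a) and (b) follow from (D3), (D2) and \eqref{REG}. For (c), take $w_i=\delta/k$ for the terms of $\theta_1$ and $w_i=|a_i|$ for those of $\theta_2$. Then $\sum w_i\le2\delta$, and
\[
\sum\log(1+k|a_i|^2/w_i)\le(k/\Lambda)\log(1+k^4/\delta)+k\delta\le k.
\]
Extend the resulting kernel $U$ by zero for $s\notin R$, and put $u(z)=\E_{t\in B_1}U(z+t,t)$. Then $|u|\le1$ and $\E_{x+B}\RE u\ge\alpha'/2$.

The set $B_2$ satisfies \eqref{REG} relative to $B$ as well, so the proof of Lemma \ref{SEL} applies to this pair. It gives $x_1$ such that, on $x_1+B_2$, the mean of $\RE u$ is at least $\alpha'/4$, the mean of $h^2$ is $O(1/k)$, and the inequalities in (D3) fail on a proportion $O(k\kappa)$.

For $z\in x_1+B_2$, only rows $s\in x_1+B_1+B_2$ enter the definition of $u(z)$. Discard the other rows from the two Gram kernels. By \eqref{COR} and \eqref{REG}, we obtain functions $\tilde u,\tilde u'$ with $\mathcal A$-norm at most $2$, which agree with $u$ and $ue(\sigma\theta_3)$ on $x_1+B_2$. Put $w=\tilde u'-\tilde u$. Then
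\begin{equation}\label{W}
\|w\|_{\mathcal A}\le4,\qquad w=u\,(e(\sigma\theta_3)-1)\quad\text{on }x_1+B_2.
\end{equation}

\emph{Step 2. Choice of the new scale.}
Call two characters $\chi,\chi'$ \emph{neighbours} if $|\E_{B_2}\chi\overline{\chi'}|\ge\sqrt\kappa$. Give $\chi$ the weight $|\widehat w(\chi)|$. Partition the characters of positive weight greedily into classes $C_1,C_2,\dots$. The class $C_j$ consists of the unused neighbours of a character $\chi_j$, chosen so that the total weight $\mu_j$ of $C_j$ is maximal. Put $\mu_j=0$ once the characters are exhausted. Then $\mu_1\ge\mu_2\ge\cdots$ and $\sum\mu_j\le4$.

The intervals $(k'/2\Lambda,\,k'/2]$, for $k'=\Lambda^ik$ and $2\le i\le m+1$, are disjoint. So we can choose $k'$ with
\begin{equation}\label{MID}
\sum_{k'/2\Lambda<j\le k'/2}\mu_j\le4/m,\qquad\text{and hence}\qquad\mu_{k'/2}\le16/(mk').
\end{equation}
Let $w_*$ be the part of $w$ coming from the classes $C_j$ with $j>k'/2$. Among these classes, the neighbours of any character have total weight at most $\mu_{k'/2}$. Expanding the square gives
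\begin{equation}\label{TAIL}
\E_{x_1+B_2}|w_*|^2\le4\mu_{k'/2}+16\sqrt\kappa\ll1/(mk').
\end{equation}

\emph{Step 3. Choice of the new Bohr set.}
Apply Lemma \ref{SAM} to $\tilde u$ and $w_*$ on $x_1+B_2$. Add the resulting characters to those of $B_2$, and take $B_3\prec B_2$. Call a point \emph{good} if it lies in $x_1+B_2$, satisfies the two inequalities in (D3), and both approximations from Lemma \ref{SAM} hold there.

By Lemma \ref{SEL} there is $x_2$ such that all but a proportion $O(k\kappa)$ of $x_2+B_3$ is good, and the means over $x_2+B_3$ satisfy
\begin{equation}\label{MEANS}
\E\RE u\ge\alpha'/8,\qquad\E h^2\ll1/k,\qquad\E|w_*|^2\ll1/(mk').
\end{equation}
At the good points of $x_2+B_3$, the functions $u$ and $w_*$ are within $2\eta^3$ of constants $u_0$ and $w_0$. By \eqref{MEANS}, $|u_0|\ge\alpha'/16$ and $|w_0|\ll k'^{-1/2}+\eta^3\ll\eta^{5/2}$. By \eqref{W}, at these points
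\begin{equation}\label{LIN}
\theta_3=\RE(cw)+O(\eta h),\qquad c=(2\pi i\sigma u_0)^{-1},\quad|c|\ll1.
\end{equation}

\emph{Step 4. The new polynomials.}
If $\chi\in C_j$ and $b\in B_3$, then $|\chi\overline{\chi_j}(b)-1|\le2\sqrt\kappa$ by \eqref{REG}. Hence on $x_2+B_3$ the part of $w$ coming from $C_j$ equals $b_j\chi_j+O(\mu_j\sqrt\kappa)$, for a constant $b_j$ with $|b_j|\le\mu_j$. Define
\[
\theta_1'=\theta_1+\theta_2+\RE\sum_{j\le k'/2\Lambda}cb_j\chi_j,\qquad
\theta_2'=\RE\sum_{k'/2\Lambda<j\le k'/2}cb_j\chi_j,
\]
and $h'=\nt{\theta-\theta_1'-\theta_2'}$. The polynomial $\theta_1'$ has length at most $2k+k'/2\Lambda\le k'/\Lambda$ and mass $k+O(1)\le k'$. By \eqref{MID}, $\theta_2'$ has mass $O(1/m)$. By \eqref{LIN}, at the good points
\[
h'\ll|w_*|+\eta h+\sqrt\kappa\ll\eta^2.
\]
This gives (D3) at scale $k'$, since $k'\ge\Lambda^2k$. Together with \eqref{MEANS} it also gives
\[
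\E_{x_2+B_3}h'^2\ll\frac1{mk'}+\frac{\eta^2}k+k\kappa\ll\frac1{mk'}.
\]
We now fix $m$, in terms of $\varepsilon$ alone, so large that (D1) and (D2) hold at scale $k'$.

We reach a scale in $[L^2,L^3]$ after at most $\ell$ repetitions. Each one adds $O(\eta^{-6}\ell)$ characters and multiplies the radius by at least $L^{-36}$. This proves the proposition.
\end{proof}

\subsection{Proof of the cyclotomic relation}
Fix the decomposition of Proposition \ref{DEC}. Implied constants may now depend on $g$ as well.

\emph{Step 1. An arithmetic progression.}
Take $B'=B(\Gamma,\rho')\prec B$. By Dirichlet's pigeonhole principle there is an integer $q$ with
\[
1\le q\le\lceil k/\rho'\rceil^{|\Gamma|}\le\exp(\ell^{C}),\qquad C=C(\varepsilon),
\]
such that $jq\in B'$ for $0\le j<k$. By (D2) and \eqref{REG}, some $z\in x+B$ satisfies
\begin{equation}\label{AP}
\sum_{0\le j<k}h(z+jq)^2\le2\delta.
\end{equation}
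Put $x_j=(\theta_1+\theta_2+\theta_3)(z+jq)$, with $\theta_3$ as above. Then $|x_j|\le2k$ and $x_j\equiv\theta(z+jq)\pmod1$.

Lift $A$ modulo $N$ to an integer matrix, and similarly its inverse and $n$. Modulo $1$ we have
\begin{equation}\label{RANK}
x_{i+j}\equiv\omega(A^{z+iq}n,A^{-jq}n)/N.
\end{equation}
Thus every Hankel matrix $H_R=(x_{i+j})_{0\le i,j<R}$ is an integer matrix plus $N^{-1}$ times an integer matrix of rank at most $2g$. It follows that $\det H_R\in N^{-2g}\Z$.

\emph{Step 2. The determinants vanish.}
Let $R_0=\lceil13k\ell/\Lambda\rceil$ and $R_0\le R\le k/2$. The contribution of $\theta_1$ to $H_R$ has rank at most $d=2k/\Lambda\le R/2$. That of $\theta_2$ has trace norm at most $\delta R$. By \eqref{AP}, that of $\theta_3$ has Hilbert--Schmidt norm at most $\sqrt{2\delta R}$, hence trace norm at most $\sqrt{2\delta}\,R$.

So the singular values of $H_R$ after the first $d$ have sum at most $R/16$. All of them are at most $k^2$. By the inequality of the means,
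\[
|\det H_R|\le k^{2d}\,8^{-R/2}<N^{-2g},
\]
where we used $L^2\le k\le L^3$. Hence $\det H_R=0$.

\emph{Step 3. A linear recurrence.}
Let $r<R_0$ be the largest index with $\det H_r\ne0$, where $\det H_0=1$. There is a monic $\Psi=\sum\Psi_iT^i\in\mathbb Q[T]$ of degree $r$ such that $y_j=\sum_i\Psi_ix_{j+i}$ vanishes for $j<r$. If $r<R\le k/2$ and $y_j=0$ for $j<R-1$, column operations give
\[
\det H_R=\pm\det H_r\cdot y_{R-1}^{R-r}.
\]
By induction, $y_j=0$ for all $j<k/2$.

\emph{Step 4. The recurrence is cyclotomic.}
Suppose $r>0$, and put $M=k/4$ and $W=(x_{M+i+j})_{0\le i,j<r}$. Then $W=D^MH_r$, where $D$ is the companion matrix of $\Psi$. The roots of
\[
Q(T)=N^{2g}\det(TH_r-W)
\]
are therefore the $M$-th powers of the roots of $\Psi$. By \eqref{RANK}, the matrix $TH_r-W$ is a matrix over $\Z[T]$ plus $N^{-1}$ times a matrix over $\Z[T]$ of rank at most $2g$. So $Q\in\Z[T]$. By Hadamard's inequality, $|Q|\le N^{2g}k^{2r}$ on the unit circle.

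The logarithmic Mahler measure of a non-zero integer polynomial is at least the sum of the absolute logarithmic Weil heights of its roots. Hence every root $\gamma$ of $\Psi$ satisfies
\[
M\deg(\gamma)\,\mathrm{ht}(\gamma)\le2gL+2r\log k\ll k\ell^2/\Lambda.
\]
Thus $\deg(\gamma)\,\mathrm{ht}(\gamma)\ll\ell^{-4}$. By Dobrowolski's theorem \cite{Do}, a non-zero algebraic number of degree at most $r$ which is not a root of unity has $\deg(\gamma)\,\mathrm{ht}(\gamma)\gg(\log3r)^{-3}\gg\ell^{-3}$. So every root of $\Psi$ is zero or a root of unity. In particular $\Psi\in\Z[T]$, which is also true when $r=0$.

Reducing the equations $y_j=0$ modulo $1$, we find $\omega(\Psi(A^q)A^{z+jq}n,n)=0$ for $0\le j<k/2$. By the Cayley--Hamilton theorem for the invertible matrix $A^q$, this holds for all $j\in\Z$. We may then remove any factors $T$ from $\Psi$. This proves Theorem \ref{MAIN}.\qed

\section{Proof of the uncertainty principle}\label{PR}

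We prove Theorem \ref{REN}. Let $\theta_*$ be the representative of $\theta-\theta_0$ in $(-\frac12,\frac12]$, and put $\Phi(y)=\E_{t\in S}\,e(X_t(y))$.

\emph{Step 1. A random walk.}
Since $\psi$ is $A$-invariant, $\lambda=\sum_y\psi(y)\psi(y+v_s)$ does not depend on $s$. By (a) and Lemma \ref{DATA}(3),
\begin{equation}\label{EDGE}
\alpha\le\E_{s\in R}\sum_y\psi(y)\psi(y+v_s)|\Phi(y)|\le\lambda\le1.
\end{equation}
A \emph{move} is a pair $J=(\sigma,s)\in\{\pm1\}\times R$. Put $v_J=\sigma v_s$, and let $\nu$ be the uniform measure on moves. Give the pair $(y,J)$ the probability
\[
\psi(y)\psi(y+v_J)\,\nu(J)/\lambda.
\]
This measure is invariant under $(y,\sigma,s)\mapsto(y+\sigma v_s,-\sigma,s)$. It is therefore the law of $(y_0,J_0)$ for a stationary reversible Markov chain $y_{j+1}=y_j+v_{J_j}$. Each $J_j=(\sigma_j,s_j)$ has law $\nu$. By \eqref{EDGE}, $\E|\Phi(y_0)|\ge\alpha/2$, so
\begin{equation}\label{START}
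\mathbb P\big(|\Phi(y_0)|\ge\alpha/4\big)\ge\alpha/4.
\end{equation}

Put $\psi_1(y)=\sum_J\nu(J)\psi(y+v_J)$. The law of $y_j$ is $\psi\psi_1/\lambda$. Given the past, $J_j$ has density $\psi(y_j+v_J)/\psi_1(y_j)$ with respect to $\nu$. Let $r_j=\psi(y_{j+1})/\psi_1(y_j)$ be the value of this density at $J_j$. Stationarity and Jensen's inequality give
\begin{equation}\label{KL}
\E\log r_j=\E\log\frac{\psi(y_j)}{\psi_1(y_j)}\le\log\frac1\lambda\le\log\frac1\alpha.
\end{equation}

\emph{Step 2. The walk is at most diffusive.}
For every function $G:R\to\mathbb C$ we have
\begin{equation}\label{BALL}
\E\Big|\sum_{l<j}\sigma_lG(s_l)\Big|^2\le j\,\E_{s\in R}|G(s)|^2.
\end{equation}
Indeed, let $b(y)=\E[\sigma_0G(s_0)\mid y_0=y]$, and let $\mathcal P$ be the transition operator, a self-adjoint contraction. By reversibility, $\E[\sigma_0G(s_0)\mid y_1]=-b(y_1)$. So the cross terms in \eqref{BALL} add up to
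\[
-2\sum_{l=1}^{j-1}(j-l)\langle b,\mathcal P^{l-1}b\rangle.
\]
This is at most zero, because $\sum_{l=1}^{j-1}(j-l)x^{l-1}\ge0$ for $-1\le x\le1$.

\emph{Step 3. Subtracting $\theta_0$.}
Let $d$ be the length of $\theta_0$, and equip $\Omega=V\times\mathbb C^d$ with counting measure times Lebesgue measure. A move acts on $\xi=(y,\zeta)\in\Omega$ by the translation
\[
\xi+J=\big(y+\sigma v_s,\ \zeta+\sigma(a_i\chi_i(s))_i\big).
\]
Define $Y_t(\xi)=X_t(y)-\RE\sum_i\zeta_i\overline{\chi_i(t)}$. By \eqref{SHIFT},
\begin{equation}\label{Y}
Y_t(\xi+J)\equiv Y_t(\xi)+\sigma\theta_*(s-t)\pmod1.
\end{equation}
Let $\zeta^{(0)}$ have independent centred complex Gaussian coordinates with $\E|\zeta^{(0)}_i|^2=w_i$, independent of the walk. Put $\xi^{(0)}=(y_0,\zeta^{(0)})$ and $\xi^{(j+1)}=\xi^{(j)}+J_j$, and write $\xi^{(j)}=(y_j,\zeta^{(j)})$.

Let $\Phi_*(\xi)=\E_{t\in S}\,e(Y_t(\xi))$. By \eqref{Y}, \eqref{BALL}, (b) and (c), for $j\le k$ we have
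\[
\E|\Phi_*(\xi^{(j)})-\Phi(y_0)|\le4\pi\sqrt{\delta_0}.
\]
Choose $\delta_0$ so that the right side is at most $\alpha^2/64$. By \eqref{START}, the set $\mathcal G=\{\xi:|\Phi_*(\xi)|\ge\alpha/8\}$ satisfies
\begin{equation}\label{GOOD}
\mathbb P(\xi^{(j)}\in\mathcal G)\ge\alpha/8\qquad(j\le k).
\end{equation}

\emph{Step 4. A step of small entropy.}
Let $p_j$ be the density of $\xi^{(j)}$, and let $h_j=-\E\log p_j(\xi^{(j)})$. This is finite, since $p_j$ is a finite mixture of Gaussians. By \eqref{BALL}, $\E|\zeta^{(k)}_i|^2\le w_i+k|a_i|^2$. The variables $y_k$ and $y_0$ have the same law, entropy is subadditive, and Gaussians maximize entropy for a given second moment. Hence, by (c),
\[
h_k-h_0\le\sum_i\log(1+k|a_i|^2/w_i)\le k.
\]
Fix $j<k$ with $h_{j+1}-h_j\le1$, and put
\[
r_j'=r_j\,p_j(\xi^{(j)})/p_{j+1}(\xi^{(j+1)}).
\]
By \eqref{KL}, $\E\log r_j'\le\log(1/\alpha)+1$. The pair $(\xi^{(j)},J_j)$ has density $p_j(\xi)\nu(J)r_j$, and moves preserve the measure on $\Omega$. It follows that $\E(1/r_j)\le1$ and $\E(1/r_j')\le1$.

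Let $\mathcal E$ be the event $\xi^{(j)}\in\mathcal G$. Using $-\log r\le1/r$ on the complement of $\mathcal E$, we get
\[
\E[1_{\mathcal E}\log(r_jr_j')]\le2\log(1/\alpha)+3.
\]
Now apply Jensen's inequality on $\mathcal E$, together with \eqref{GOOD}:
\begin{align*}
\sum_J\nu(J)\int_{\mathcal G}\sqrt{p_j(\xi)\,p_{j+1}(\xi+J)}\,d\xi
&\ge\E\big[1_{\mathcal E}(r_jr_j')^{-1/2}\big]\\
&\ge\frac\alpha8\exp\Big(-\frac4\alpha\big(2\log(1/\alpha)+3\big)\Big)=:\alpha''.
\end{align*}
The same lower bound holds for the average over the moves $J=(\sigma,s)$ with one fixed sign $\sigma$. We fix this sign.

\emph{Step 5. The kernel.}
Put $\Theta=1_{\mathcal G}\sqrt{p_j}\;\overline{\Phi_*}/|\Phi_*|$, which has $L^2$-norm at most one. For $J=(\sigma,s)$ define
\[
U(s,t)=\int_\Omega\Theta(\xi)\,e(Y_t(\xi))\sqrt{p_{j+1}(\xi+J)}\,d\xi.
\]
This is a Gram kernel. Averaging over $t$ replaces $e(Y_t)$ by $\Phi_*$, so $\E U(s,t)\ge\alpha\alpha''/8=:\alpha'$. By \eqref{Y} and a change of variable,
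\[
U(s,t)\,e(\sigma\theta_*(s-t))=\int_\Omega\Theta(\xi-J)\,e(Y_t(\xi))\sqrt{p_{j+1}(\xi)}\,d\xi.
\]
This is also a Gram kernel, and the theorem is proved.\qed

\section{Additional proofs}\label{PA}

\subsection{Proof of Theorem \ref{DECAY}}
Suppose that \eqref{BIAS} holds for some unit vector, and take $z,q,\Psi$ from Theorem \ref{MAIN}. We choose the present constant $C$ so large that $o(A,p)>2q(\log N)^6$. Then the elements $\lambda_i^q$ are distinct. Modulo $p$ we have $\omega(A^tn,n)=\sum_ic_i\lambda_i^t$, with some $c_i\neq0$. Theorem \ref{MAIN} gives
\[
\sum_ic_i\lambda_i^z\,\Psi(\lambda_i^q)\,(\lambda_i^q)^j=0\qquad\text{for all }j,
\]
so $\Psi(\lambda_i^q)=0$ for some $i$.

The $M$-th cyclotomic polynomial has degree at least $\sqrt{M/2}$. Hence $\lambda_i$ has order at most $2q(\log N)^6$. The eigenvalues are simple, and $\pm1$ can only occur with even multiplicity, so $\lambda_i^{-1}$ is an eigenvalue different from $\lambda_i$. The ratio $\lambda_i^2$ now contradicts the lower bound on $o(A,p)$.

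So \eqref{BIAS} fails for every unit vector. The assertion follows by polarization, since $\sum_{l=0}^3\|\varphi+i^l\varphi'\|^2=8$.\qed

\subsection{Proof of Theorem \ref{QUE} and Corollary \ref{WEIL}}
If $\varphi,\varphi'$ are eigenvectors of $U_N(A)$, then $|\langle\pi(A^tn)\varphi,\varphi'\rangle|$ does not depend on $t$. For $n\in\Z^{2g}\setminus\{0\}$, the span of the orbit of $n$ is not isotropic, so some integer $\omega(A^tn,n)$ is non-zero. It is non-zero modulo $p$ for large $N$, because $o(A,p)<p^{4g^2}$ forces $p\to\infty$. Theorem \ref{QUE} follows by truncating the Fourier series of $F$ and applying Theorem \ref{DECAY} to each remaining $n\neq0$.

In Corollary \ref{WEIL} the group $H$ is cyclic. A generator $A$ satisfies $o(A,p)\ge|H|/2$ and $\omega(Av,v)\ne0$, so Theorem \ref{DECAY} applies.\qed

\subsection{Proof of Corollary \ref{COUNT}}
The complex eigenvalues $\gamma_i$ of $A$ are algebraic units. So $\prod_{i\ne j}((\gamma_i/\gamma_j)^M-1)$ is a non-zero integer of size $e^{O(M)}$, and it is divisible by every prime with $o(A,p)=M$. Hence $O(y^2)$ primes have $o(A,p)\le y$.

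By Theorem \ref{QUE}, apart from finitely many exceptions, every $N\le X$ with $\Delta_A(F,N)>\varepsilon$ has all its prime factors in a set of at most $Y=\exp((\log\log X)^{C'})$ primes. This gives the first bound. For the second, replace these primes by the smallest ones, which are at most $Y^2$. The number of integers up to $X$ with no prime factor above $Y^2$ is $O(X\exp(-\log X/(4\log Y)))$ \cite[Chapter III.5]{Te}.\qed

\end{document}
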